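\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\ol}{\overline}
\newcommand{\pr}{\partial}
\newcommand{\Td}{\widetilde}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\supp}{supp}

\title[Balanced Contact Forms]{Balanced Contact Forms and the Quantization of the CR Yamabe Problem}
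\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a compact embeddable strictly pseudoconvex CR manifold, the eigenfunctions of the Toeplitz operator of a contact form with eigenvalues of size $k$ define a Kodaira embedding. We call the contact form balanced if it is recovered exactly from this embedding. We prove a CR analogue of Donaldson's theorem, without any group action: a nondegenerate contact form of constant Tanaka--Webster scalar curvature is the limit of locally unique balanced forms. Moreover, whenever the CR Yamabe constant is smaller than that of the sphere, balanced forms exist for all large $k$ and converge to the set of CR Yamabe minimizers, with no nondegeneracy assumption.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

Let $A$ be the Toeplitz operator of the Reeb vector field of a contact form on a compact embeddable strictly pseudoconvex CR manifold $X$. Herrmann, Hsiao, Marinescu and Shen \cite{HHMS} showed that the kernel of $\chi(k^{-1}A)$, $\chi\in\cC^\infty_c(\R_+)$, has an asymptotic expansion as $k\to+\infty$. They deduced CR versions of Kodaira's embedding theorem and of Tian's approximation theorem. Chang, Herrmann and Hsiao \cite{CHH} then identified the second coefficient with the Tanaka--Webster scalar curvature (see \cite{HSh,PS} for later work on the coefficients). For positive line bundles, the corresponding facts are the input of Donaldson's theorem \cite{D1}: if the automorphism group is discrete, a K\"ahler metric of constant scalar curvature is the limit of balanced metrics, that is, of metrics induced \emph{exactly} by their own Kodaira embeddings. The aim of this paper is to prove the CR counterpart of this theorem.

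A literal translation of Donaldson's condition would require $\chi(k^{-1}A)(x,x)$ to be constant. This would map $X$ smoothly into a finite dimensional sphere, which is in general impossible \cite{Fo,Fa}. Such maps are obtained in \cite{HHL} after a change of the CR structure. We keep the CR structure fixed and use another condition, which reduces to Donaldson's for a single Fourier mode on a circle bundle (Example~\ref{ex}).

Here is the setting; further notation is collected in Section~\ref{s:prelim}. Throughout, $(X,T^{1,0}X)$ is a compact connected orientable embeddable strictly pseudoconvex CR manifold of dimension $2n+1$, $n\geq1$. Let $\cP$ be the space of contact forms $\xi$ with $\ker\xi=\operatorname{Re}T^{1,0}X$ and positive Levi form, with the $\cC^\infty$ topology. Each $\xi\in\cP$ has a Reeb field $\mathcal T$, a Tanaka--Webster scalar curvature $R=R(\xi)$, a sublaplacian $\Delta_b\geq0$ and a volume form $dV_\xi=\frac{2^{-n}}{n!}\xi\wedge(d\xi)^n$. Let $\cP_1\subset\cP$ consist of the forms of volume one. The CR Yamabe constant is
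\[
Y(X)=\inf_{\xi\in\cP_1}\mathcal S(\xi),\qquad \mathcal S(\xi)=\int_XR\,dV_\xi .
\]
Let $\Pi_\xi$ be the orthogonal projection of $L^2(X,dV_\xi)$ onto the space $H^0_b(X)$ of CR functions. The operator $A_\xi=\Pi_\xi(-i\mathcal T)\Pi_\xi$ on $H^0_b(X)$ has eigenvalues $0=\lambda_0<\lambda_1\leq\cdots\to+\infty$ and an orthonormal basis of smooth eigenfunctions $f_0,f_1,\ldots$. We recall the following result.

\begin{theorem}[\cite{HHMS}, {\cite[Theorem 1.2]{CHH}}]\label{t:CHH}
For $\xi\in\cP$ and $g\in\cC^\infty_c(\R_+)$,
\[
\sum_jg(\lambda_j/k)|f_j|^2=\frac{k^{n+1}}{2\pi^{n+1}}\int g(t)t^ndt+\frac{k^n}{4\pi^{n+1}}R\int g(t)t^{n-1}dt+O(k^{n-1}).
\]
\end{theorem}

Fix once and for all $\chi\in\cC^\infty_c(\R_+)$ with $\chi\geq0$, $\chi\not\equiv0$, and put $I_l=\int\chi(t)t^ldt$. The Kodaira map of $\xi$ is
\[
F_k=\big(\chi(\lambda_j/k)^{1/2}f_j\big)_j\colon X\to\C^{N_k},
\]
where only the finitely many nonzero components are kept. On the target we have the Hamiltonian $H(z)=\sum\lambda_j|z_j|^2$.

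\begin{definition}\label{d:bal}
A form $\xi\in\cP$ is \emph{$k$-balanced} if the function
\[
\beta_k(\xi):=\frac1k\Big((n+1)H(F_k)-|\pr_bF_k|^2_\xi\Big)=\frac1k\sum_j\chi(\lambda_j/k)\Big((n+1)\lambda_j|f_j|^2-|\pr_bf_j|^2_\xi\Big)
\]
is constant on $X$.
\end{definition}

This condition has two interpretations. First, for a CR immersion $F\colon X\to\C^N$ the contact form $\Theta_F=|\pr_bF|^2_\xi\,\xi$ does not depend on the choice of $\xi\in\cP$. If $F_k$ is an immersion, then $\xi$ is $k$-balanced if and only if
\begin{equation}\label{e:FS}
\xi=\frac{\Theta_{F_k}}{(n+1)H(F_k)-c}
\end{equation}
for a constant $c$. So a balanced form is recovered exactly from its finite dimensional embedding, and \eqref{e:FS} plays the role of the Fubini--Study map. Second, the $k$-balanced forms in $\cP_1$ are the critical points on $\cP_1$ of the \emph{spectral action}
\[
\cZ_k(\xi)=\sum_jG(\lambda_j/k),\qquad G(t)=\int_t^{+\infty}\chi ;
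\]
see Lemma~\ref{l:var}.

A form of constant scalar curvature is \emph{nondegenerate} if $(n+1)\Delta_b-R$ is injective on functions of mean zero. This is automatic when $R\leq0$. Our first result is the analogue of Donaldson's theorem.

\begin{theorem}\label{t:A}
\textup{(i)} Let $\xi_\infty\in\cP_1$ be a nondegenerate form of constant scalar curvature. There is a neighborhood $\mathcal N$ of $\xi_\infty$ in $\cP_1$ which, for every sufficiently large $k$, contains exactly one $k$-balanced form $\xi_k$. Its Kodaira map is a CR embedding, and there are $u_l\in\cC^\infty(X)$ with
\[
\xi_k\sim\big(1+k^{-1}u_1+k^{-2}u_2+\cdots\big)\xi_\infty\quad\text{in the $\cC^\infty$ topology}.
\]

\textup{(ii)} Conversely, any limit in $\cP$ of $k_\nu$-balanced forms, $k_\nu\to+\infty$, has constant scalar curvature.
\end{theorem}

Our main result dispenses with nondegeneracy.

\begin{theorem}\label{t:B}
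Assume $Y(X)<Y(S^{2n+1})$, and let $\mathscr Y\subset\cP_1$ be the set of minimizers of $\mathcal S$. There is a neighborhood $\mathcal N$ of $\mathscr Y$ in $\cP_1$ such that, for every sufficiently large $k$, the function $\cZ_k$ attains its minimum over $\mathcal N$ at a $k$-balanced form $\xi_k$ whose Kodaira map is a CR embedding. Every sequence $k_\nu\to+\infty$ has a subsequence along which $\xi_{k_\nu}$ converges in $\cC^\infty$ to an element of $\mathscr Y$, and
\[
\cZ_k(\xi_k)=\frac{I_{n+1}}{2(n+1)\pi^{n+1}}\,k^{n+1}+\frac{I_n}{4n\pi^{n+1}}\,Y(X)\,k^n+o(k^n).
\]
\end{theorem}

For $X$ different from the standard sphere, the inequality $Y(X)<Y(S^{2n+1})$ is known if $n=1$ \cite{CMY,Tak}, if $n\geq2$ and $X$ is not spherical \cite{JL2}, and if $n\geq3$ and $X$ is spherical \cite{CCY}. For spherical $X$ with $n=2$ it is known under additional hypotheses \cite{CCY,CC}. On the sphere, the standard form is balanced by symmetry. So, in contrast with the K\"ahler case, no stability condition appears.

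\begin{corollary}\label{c:C}
\textup{(i)} Assume that $X$ is not a five dimensional spherical CR manifold. Then for all large $k$ there is a $k$-balanced form in $\cP_1$ whose Kodaira map is a CR embedding.

\textup{(ii)} Assume $Y(X)\leq0$. Then the forms $\xi_k$ of Theorem~\ref{t:B} are, for large $k$, uniquely determined and invariant under all CR automorphisms. Any given compact subset of $\cP_1$ contains no other $k$-balanced form when $k$ is large.
\end{corollary}

The proofs rest on a convexity property of $\cZ_k$. Fix $\xi_0\in\cP$, and parametrize $\cP$ by the densities $\mu=dV_\xi/dV_{\xi_0}$. We regard $\cZ_k$ as a function of $\mu$, and take norms and orthogonality in $L^2(X,dV_{\xi_0})$.

\begin{theorem}\label{t:D}
Let $\cK\subset\cP$ be compact. There are a neighborhood $\cU$ of $\cK$, a finite dimensional space $V\subset\cC^\infty(X,\R)$ containing the constants, and $k_0>0$, such that
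\[
d^2\cZ_k(\mu)(u,u)\geq k^n\|u\|^2\quad\text{for all }\mu\in\cU,\ k\geq k_0,\ u\in\cC^\infty(X,\R),\ u\perp V.
\]
\end{theorem}

\begin{remark}
\textup{(i)} Theorem~\ref{t:D} does not follow from Theorem~\ref{t:CHH}, since the estimate must hold for functions $u$ oscillating at every scale. The operators $A_\xi$ do not commute with the Reeb flow in general, and we have no moment map picture to supply positivity. Instead we compute the Hessian on the Heisenberg group, on every Landau level, and find that it is positive for every $\chi\geq0$.

\textup{(ii)} The plan of solving the equation to all orders and then correcting with a polynomial loss is Donaldson's \cite{D1}. Balancing with a weighted sum of levels appears in the work of Ross and Thomas on orbifolds \cite{RT}, and the Hessian of the balancing energy in the K\"ahler case was studied by Fine \cite{Fi}. Critical points of spectral functionals under conformal changes were considered by El Soufi and Ilias \cite{EI} and, for the Kohn Laplacian, by Aribi and Son \cite{AS}.

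\textup{(iii)} We do not claim that $\xi_k$ minimizes $\cZ_k$ on all of $\cP_1$.
\end{remark}

\begin{example}\label{ex}
Let $X$ be the circle bundle of the dual of a positive Hermitian line bundle $L\to M$, and let $\xi$ be the connection form. The eigenspace of $A_\xi$ with eigenvalue $m$ is $H^0(M,L^m)$. Its elements satisfy $|\pr_bf|^2_\xi=(nm-\frac12\Delta_b)|f|^2$. If $\rho_m$ is the Bergman kernel function of $L^m$, normalized with $dV_\xi$, then
\[
k\beta_k=\sum_m\chi(m/k)\big(m+\tfrac12\Delta_b\big)\rho_m .
\]
Expressions of the form $(m+\frac12\Delta_b)\rho_m$ occur in \cite{D2}. If only one $m$ contributes, then $\xi$ is $k$-balanced exactly when $\rho_m$ is constant, which is Donaldson's condition.
\end{example}

\section{Preliminaries}\label{s:prelim}

\subsection{Notations}
We write $dV_0=dV_{\xi_0}$ and $\Pi=\Pi_{\xi_0}$, and $(\cdot|\cdot)$, $\|\cdot\|$ for the inner product and norm of $L^2(X,dV_0)$. Let $\Lambda=(1+\Delta)^{1/2}$, where $\Delta$ is the Laplacian of a Riemannian metric with volume form $dV_0$. The Sobolev space $H^s$ has the norm $\|u\|_s=\|\Lambda^su\|$, and $H^s_b=\Pi H^s$. The operator $u\mapsto(u|g)f$ is denoted by $f\otimes\ol g$. Divided differences are written
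\[
[g(t)]_{t_1,t_2}=\frac{g(t_1)-g(t_2)}{t_1-t_2},\qquad [g(t)]_{t_1,t_1}=g'(t_1).
\]

A \emph{smooth family} depends smoothly on a parameter $p$ in a neighborhood of a compact subset of some $\R^d$; estimates refer to that compact set. An estimate which holds uniformly for each smooth family in $\cP$ holds uniformly on each compact subset of $\cP$. Indeed, a convergent sequence $\mu_\nu\to\mu_\infty$ has a subsequence converging faster than any exponential. This subsequence lies on the smooth curve $\mu_\infty+\sum\phi_\nu(p)(\mu_\nu-\mu_\infty)$, where the $\phi_\nu$ are bump functions at $p=2^{-\nu}$ with disjoint supports.

\subsection{Tools from microlocal analysis}
Let $\Psi^m_{\rm cl}\subset\Psi^m_{1,0}\subset\Psi^m_{1/2,1/2}$ be the usual classes of pseudodifferential operators on $X$. The last class is stable under products and adjoints, and its elements map $H^{s+m}$ to $H^s$. The commutator of one of its elements with a scalar operator in $\Psi^r_{1,0}$ lies in $\Psi^{m+r-1/2}_{1/2,1/2}$.

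By Boutet de Monvel and Sj\"ostrand \cite{BS} (see also \cite{Hs}), $\Pi$ belongs to $\Psi^0_{1/2,1/2}$ and is microlocally supported on $\Sigma=\{t\xi_0:t>0\}$. On a small patch $D$, modulo a smooth kernel,
\begin{equation}\label{e:BS}
\Pi(x,y)\equiv\int_0^\infty e^{it\varphi(x,y)}a(x,y,t)\,dt,
\end{equation}
where $a$ is a classical symbol of order $n$ with leading term $t^n/(2\pi^{n+1})$ on the diagonal. The phase satisfies $\operatorname{Im}\varphi\geq0$, vanishes exactly on the diagonal, and has $d_x\varphi=-d_y\varphi=\xi_0$ there. For any section $W$ of $T^{1,0}X$, the functions $\ol W_x\varphi$ and $W_y\varphi$ vanish to infinite order on the diagonal.

By Boutet de Monvel and Guillemin \cite[Proposition 2.13]{BG}, for each $P\in\Psi^m_{\rm cl}$ there is $\Td P\in\Psi^m_{\rm cl}$ with $[\Td P,\Pi]=0$ and $\Pi\Td P\Pi=\Pi P\Pi$. The principal symbols of $P$ and $\Td P$ agree on $\Sigma$. We need a version with parameters.

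\begin{lemma}\label{l:lift}
Let $P_p$ be a smooth family in $\Psi^m_{\rm cl}$, $m\in\{0,1\}$, with principal symbols positive on $\Sigma$, such that $\Pi P_p\Pi$ is symmetric and positive definite on $H^0_b(X)$. Then $\Td P_p$ can be chosen as a smooth family of positive definite elliptic self-adjoint operators.
\end{lemma}

\begin{proof}
The conditions $[P,\Pi]=0$ and $\Pi P\Pi=0$ define two closed subspaces of the Fr\'echet space $\Psi^m_{\rm cl}$, whose sum is the whole space. Smooth families lift along continuous linear surjections of Fr\'echet spaces \cite[Chapters 43, 44, 50]{Tr}. So $\Td P_p$ can be taken smooth in $p$, and symmetric after averaging with its adjoint.

Let $S\in\Psi^{m/2}_{\rm cl}$ be microlocally supported away from $\Sigma$ and elliptic outside a small conic neighborhood of $\Sigma$. Since $S\Pi$ is smoothing, adding a large multiple of $(1-\Pi)S^*S(1-\Pi)$ makes the principal symbols positive. By G\aa rding's inequality, we obtain positive definite operators by adding a large multiple of $(1-\Pi)1_{[0,M]}(\Lambda)(1-\Pi)$, with $M$ large. Both corrections commute with $\Pi$ and vanish on $H^0_b(X)$.
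\end{proof}

\subsection{CR geometry}
For $W\in T^{1,0}X$ put $|W|^2_\xi=-i\,d\xi(W,\ol W)$, and let $|\pr_bf|_\xi$ be the dual norm. For real $u$, the sublaplacian is given by $\int u\Delta_bu\,dV_\xi=2\int|\pr_bu|^2_\xi dV_\xi$. With $q=2+2/n$, the curvature transforms as \cite{JL1}
\begin{equation}\label{e:yam}
R(w^{2/n}\xi)=w^{1-q}(q\Delta_bw+Rw).
\end{equation}
We identify $\xi=\mu^{1/(n+1)}\xi_0$ with $\mu$. To a variation $u$ of $\mu$ we associate
\begin{equation}\label{e:v}
v=\frac{u}{(n+1)\mu},
\end{equation}
so that the variation of $\xi$ is $v\xi$. Then \eqref{e:yam} gives
\begin{equation}\label{e:lin}
dR(\mu)u=(n+1)\Delta_bv-Rv,\qquad d\mathcal S(\mu)u=\tfrac n{n+1}(R|u).
\end{equation}

If $f$ is CR, Stokes' theorem for $i\ol f\,df\wedge\xi\wedge(d\xi)^{n-1}$ yields
\begin{equation}\label{e:stokes}
n\int(-i\mathcal Tf)\ol f\,dV_\xi=\int|\pr_bf|^2_\xi\,dV_\xi .
\end{equation}
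Using a partition of unity, choose a column $\nabla$ of finitely many global sections of $T^{1,0}X$ with $n|\nabla f|^2=|\pr_bf|^2_{\xi_0}$. By \eqref{e:stokes}, $A_\xi=B_\mu^{-1}Q_\mu$ on $H^0_b(X)$, where
\begin{equation}\label{e:pencil}
B_\mu=\Pi\mu\Pi,\qquad Q_\mu=\Pi\mu(-i\mathcal T)\Pi=\Pi\nabla^*\mu^{\frac n{n+1}}\nabla\Pi .
\end{equation}
Thus $Q_\mu f_j=\lambda_jB_\mu f_j$ and $(B_\mu f_j|f_i)=\delta_{ij}$.

For a section $W$ of $T^{1,0}X$, the adjoint of $\ol W\Pi=0$ reads $\Pi W=\Pi h$ with a smooth function $h$. Hence $W\Pi=[W,\Pi]+\Pi h$, and
\begin{equation}\label{e:half}
\nabla\Pi\in\Psi^{1/2}_{1/2,1/2}.
\end{equation}

\begin{lemma}\label{l:comp}
If $Y(X)<Y(S^{2n+1})$, then $\mathscr Y$ is nonempty and compact. If $Y(X)\leq0$, then $\cP_1$ contains exactly one form of constant scalar curvature.
\end{lemma}

\begin{proof}
Existence, and uniqueness for $Y(X)\leq0$, are in \cite{JL1}. For compactness when $Y(X)>0$ we recall the standard argument. A minimizer $w^{2/n}\xi_0$ satisfies $\|w\|_{L^q}=1$ and $q\Delta_bw+R(\xi_0)w=Y(X)w^{q-1}$. Fix $Y'\in(Y(X),Y(S^{2n+1}))$. The sharp Sobolev inequality on the Heisenberg group and a partition of unity give $Y'\|f\|^2_{L^q}\leq q(\Delta_bf|f)+C\|f\|^2$. Testing the equation with $w^{1+2\delta}$ and using H\"older's inequality, we get
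\[
\Big(\tfrac{1+2\delta}{(1+\delta)^2}Y'-Y(X)\Big)\|w^{1+\delta}\|^2_{L^q}\leq C\|w^{1+\delta}\|^2 .
\]
For small $\delta>0$ this bounds $w$ in $L^{q(1+\delta)}$. Subelliptic regularity \cite{FS,JL1} then bounds $w$ in $\cC^\infty$, and limits are positive by the strong maximum principle.
\end{proof}

The Heisenberg group is $\He=\C^n\times\R$, with product $(w,\theta')(z,\theta)=(w+z,\theta'+\theta+\operatorname{Im}w\cdot\ol z)$, dilations $\delta_r(z,\theta)=(rz,r^2\theta)$ and gauge $|(z,\theta)|_\He=(|z|^4+\theta^2)^{1/4}$. Its contact form is $d\theta+\operatorname{Im}(\ol z\cdot dz)$, and the associated volume is Lebesgue measure. The fields $Z_\alpha=\pr_{z_\alpha}+\frac i2\ol z_\alpha\pr_\theta$ are a left invariant orthonormal frame, and $\Delta_b=-\sum(Z_\alpha\ol Z_\alpha+\ol Z_\alpha Z_\alpha)$. The joint spectrum of $(-i\pr_\theta,\Delta_b)$ is the closure of the set of points $(\tau,|\tau|(n+2\ell))$, $\tau\neq0$, $\ell=0,1,\ldots$. The spectral resolution is $\sum_\ell\int\Pi_{\tau,\ell}\,d\tau$, where
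\begin{equation}\label{e:landau}
\Pi_{\tau,\ell}(x,y)=\frac{|\tau|^n}{2\pi^{n+1}}e^{i\tau\theta}L^{n-1}_\ell(|\tau||z|^2)e^{-|\tau||z|^2/2},\qquad(z,\theta)=y^{-1}x,
\end{equation}
and $L^{n-1}_\ell$ is the Laguerre polynomial \cite{Th}. For $t>0$ we write
\[
\Pi_t=\Pi_{t,0}=\frac{t^n}{2\pi^{n+1}}e^{it\varphi_0},\qquad\varphi_0(x,y)=\theta+\tfrac i2|z|^2 .
\]

\section{Proofs of Theorems~\ref{t:A}, \ref{t:B} and \ref{t:D}}

We write $t_j=\lambda_j/k$ and $t_*=\max\supp\chi$. For $g\in\cC_c(\R)$ put
\[
K_{g,k}=\sum_jg(t_j)f_j\otimes\ol f_j,\qquad e_k=\frac1k\sum_j\chi(t_j)|\pr_bf_j|^2_\xi .
\]
We cut off $G$ on the negative axis, so that $G\in\cC^\infty_c(\R)$. The exponents $N$ in polynomial bounds may change from line to line.

\subsection{Variations of the spectral action}
The eigenvalue problem \eqref{e:pencil} makes sense for continuous positive $\mu$.

\begin{lemma}\label{l:smooth}
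Let $\cK\subset\cP$ be compact and $s\geq n+2$ an integer. There is $r>0$ such that on the $r$-neighborhood of $\cK$ in $H^s$ the maps $\mu\mapsto\cZ_k\in\R$ and $\mu\mapsto\beta_k,e_k\in H^s$ are smooth. Their first two derivatives are $O(k^N)$ for $k\geq1$. The eigenfunctions lie in $H^{s+1/2}_b$.
\end{lemma}

\begin{proof}
Let $\sigma$ be an integer with $|\sigma|\leq s$. By \eqref{e:half}, the operators $Q_\mu,B_\mu\colon H_b^{\sigma+1/2}\to H_b^{\sigma-1/2}$ depend smoothly on $\mu\in H^s$. By Lemma~\ref{l:lift}, $Q_\mu+B_\mu$ is invertible between these spaces for $\mu\in\cK$. Hence it is uniformly invertible on the $r$-neighborhood if $r$ is small. This gives the regularity of the eigenfunctions.

Put $E(z)=(Q_\mu-zB_\mu)^{-1}=\sum(\lambda_j-z)^{-1}f_j\otimes\ol f_j$. We claim that
\[
\|E(z)\|_{H_b^{\sigma-1/2}\to H_b^{\sigma+1/2}}\leq C(1+|z|)^{|\sigma|+1}|\operatorname{Im}z|^{-1}.
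\]
For $\sigma=0$ this is the spectral theorem. For $\sigma>0$ it follows by induction from $E(z)=E(-1)+(z+1)E(-1)B_\mu E(z)$, and for $\sigma<0$ by duality. For $g\in\cC^\infty_c(\R)$ with almost analytic extension $\Td g$, the Helffer--Sj\"ostrand formula \cite{DS} gives
\begin{equation}\label{e:HS}
K_{g,k}=\frac k\pi\int_\C\ol\pr\Td g(z)\,E(kz)\,d\!\operatorname{Re}z\,d\!\operatorname{Im}z .
\end{equation}
So $K_{g,k}\colon H_b^{\sigma-1/2}\to H_b^{\sigma+1/2}$ is smooth in $\mu$, and each derivative is polynomially bounded in $k$. If $g_1\in\cC^\infty_c(\R)$ equals $1$ on $\supp g$, then $K_{g,k}=K_{g,k}(B_\mu K_{g_1,k})^{2s}$. Hence the same holds for $K_{g,k}\colon H_b^{-s-1/2}\to H_b^{s+1/2}$.

By the min-max principle and the Weyl law for $A_{\xi_0}$ \cite[\S13]{BG}, the rank of $K_{g,k}$ is $O(k^{n+1})$. The same is then true for its finite differences, directional derivatives and Taylor remainders. So the operator norm can be replaced by the trace norm. Finally, by \eqref{e:half}, the maps $(f,g)\mapsto f\ol g$ and $(f,g)\mapsto\langle\nabla f,\nabla g\rangle$ are bounded from $H_b^{s+1/2}\times H_b^{s+1/2}$ to $H^s$. They therefore extend to trace class kernels, which proves the lemma.
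\end{proof}

With $v$ as in \eqref{e:v}, define
\[
m_{ij}(t,x)=k^{-1}\langle\pr_bf_j,\pr_bf_i\rangle_\xi-(n+1)t\,f_j\ol f_i,\qquad M_{ij}(t)=\int_Xv\,m_{ij}(t,\cdot)\,dV_\xi .
\]

\begin{lemma}\label{l:var}
We have $d\cZ_k(\mu)u=\frac1{n+1}(\beta_k|u)$ and
\begin{equation}\label{e:hess}
d^2\cZ_k(\mu)(u,u)=\int_Xe_kv^2\,dV_\xi-\sum_{i,j}\big[\chi(t)|M_{ij}(t)|^2\big]_{t_i,t_j}.
\end{equation}
\end{lemma}

\begin{proof}
Dots denote derivatives along the line through $\mu$ in the direction $u$. From \eqref{e:pencil},
\[
((k^{-1}\dot Q-t\dot B)f_j|f_i)=M_{ij}(t),\qquad\ddot B=0,\qquad(\ddot Qf_j|f_j)=-\int v^2|\pr_bf_j|^2_\xi\,dV_\xi .
\]
Differentiating \eqref{e:HS} with $\dot E(z)=-E(z)(\dot Q-z\dot B)E(z)$ gives
\[
\dot K_{g,k}=\sum_{i,j}[g(t)M_{ij}(t)]_{t_i,t_j}\,f_i\otimes\ol f_j .
\]
Since $\cZ_k=\Tr(K_{G,k}B_\mu)$, we obtain
\[
\dot\cZ_k=-\sum_j\chi(t_j)M_{jj}(t_j)=-\Tr\big(k^{-1}K_{\chi,k}\dot Q-K_{t\chi,k}\dot B\big).
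\]
The middle expression equals $\int v\beta_k\,dV_\xi$, which is the first formula. Differentiating the last expression and using $M_{ji}=\ol{M_{ij}}$ gives \eqref{e:hess}.
\end{proof}

\subsection{The expansion with parameters}
For a single contact form, the next lemma is \cite[Theorem 1.1]{HHMS}. To control parameters we use commuting lifts, a route mentioned in the introduction of \cite{HHMS}.

\begin{lemma}\label{l:exp}
Let $\mu=\mu_p$ be a smooth family in $\cP$ and $g\in\cC^\infty_c(\R_+)$. Then $K_{g,k}(x,y)=O(k^{-\infty})$ away from the diagonal, and on $D\times D$
\[
K_{g,k}(x,y)=\int_0^\infty e^{ikt\varphi(x,y)}b\,dt+O(k^{-\infty}),\qquad b\sim\sum_{l\geq0}k^{n+1-l}b_l(x,y,t,p).
\]
The functions $b,b_l$ are smooth, with $t$-support in a fixed compact subset of $\R_+$, and
\[
b_0(x,x,t,p)=\frac{t^n}{2\pi^{n+1}\mu(x)}\,g\big(\mu(x)^{-\frac1{n+1}}t\big).
\]
All estimates hold with all derivatives, including those in $p$.
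\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:lift} to $B_\mu$ and $Q_\mu+B_\mu$, obtaining $\Td B$ and $\Td Q+\Td B$. Then $\Td A=\Td B^{-1/2}\Td Q\Td B^{-1/2}$ is a smooth family of elliptic self-adjoint operators in $\Psi^1_{\rm cl}$ commuting with $\Pi$. Its principal symbol is positive and equals $t\mu^{-1/(n+1)}$ at $t\xi_0$. Moreover
\[
K_{g,k}=S_k\Pi,\qquad S_k=\Td B^{-1/2}g(\Td A/k)\Td B^{-1/2}.
\]
By the functional calculus for elliptic operators (\cite[Chapter XII]{Tay}, \cite[Chapter 8]{DS}), $S_k$ is, modulo $O(k^{-\infty})$, a semi-classical pseudodifferential operator. Its symbol has an expansion in $k^{-1}$, is smooth in $p$, and is supported in a compact subset of $T^*X\setminus0$. Its principal symbol is $\sigma(\Td B)^{-1}g(\sigma(\Td A))$.

Such an operator is $O(k^{-\infty})$ off the diagonal and on smooth functions. It remains to apply it to \eqref{e:BS}, after replacing $t$ by $kt$. Since $d_x\varphi\neq0$, integration by parts in the space variable removes the contributions of small and of large $t$. For $t$ in a compact subset of $\R_+$ we use the complex stationary phase formula \cite{MS}. It gives $S_k(e^{ikt\varphi}a)=e^{ikt\varphi}a'+O(k^{-\infty})$, where $a'$ has an expansion in $k^{-1}$. The leading term of $a'$ is that of $a$ times an almost analytic extension of the principal symbol of $S_k$, evaluated at $t\,d_x\varphi$. This formula holds uniformly with parameters and may be differentiated in them.
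\end{proof}

On the diagonal, $W_x\varphi=\ol W_y\varphi=0$ and $iW_x\ol W_y\varphi=|W|^2_{\xi_0}$. So Lemma~\ref{l:exp} gives full expansions in integer powers of $k$, smooth in $p$, which begin with
\begin{equation}\label{e:diag}
\begin{split}
\sum g(t_j)|f_j|^2&=\frac{k^{n+1}}{2\pi^{n+1}}\int g\,t^ndt+O(k^n),\\
\frac1k\sum g(t_j)|\pr_bf_j|^2_\xi&=\frac{n\,k^{n+1}}{2\pi^{n+1}}\int g\,t^{n+1}dt+O(k^n).
\end{split}
\end{equation}
In particular, $e_k=e_\infty k^{n+1}+O(k^n)$ with $e_\infty=nI_{n+1}/(2\pi^{n+1})$. We define the quantized scalar curvature by
\[
R_k=\frac1{\kappa k^n}\Big(\beta_k-\frac{I_{n+1}}{2\pi^{n+1}}k^{n+1}\Big),\qquad\kappa=\frac{I_n}{4\pi^{n+1}}.
\]

\begin{lemma}\label{l:Rk}
For smooth families, $R_k$ has an expansion $R_k\sim R+k^{-1}r_1+k^{-2}r_2+\cdots$, valid with all derivatives in $x$ and $p$. Uniformly in $p$,
\begin{equation}\label{e:Zexp}
\cZ_k=\frac{I_{n+1}}{2(n+1)\pi^{n+1}}k^{n+1}\Vol(\xi)+\frac\kappa nk^n\mathcal S(\xi)+o(k^n).
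\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e:diag}, $\beta_k\sim\sum k^{n+1-l}\beta^{(l)}$ with $\beta^{(0)}=I_{n+1}/(2\pi^{n+1})$. The function $g(t)=G(t)-G(2t)$, $t\geq0$, lies in $\cC^\infty_c(\R_+)$. So Theorem~\ref{t:CHH} and Lemma~\ref{l:exp} give
\[
\cZ_k-\cZ_{k/2}=\frac{(1-2^{-n-1})I_{n+1}}{2(n+1)\pi^{n+1}}k^{n+1}\Vol(\xi)+(1-2^{-n})\frac\kappa nk^n\mathcal S(\xi)+O(k^{n-1}),
\]
and this may be differentiated in $p$. Summing over $k,k/2,k/4,\ldots$ gives \eqref{e:Zexp}. Differentiating in an arbitrary direction $u$, and using Lemma~\ref{l:var} and \eqref{e:lin}, gives $\beta^{(1)}=\kappa R$.
\end{proof}

Next we describe the scaling limit. Let $k=k_\nu\to+\infty$ and let $\mu=\mu_\nu$ converge in $\cP$. After changing $\xi_0$ we may assume $\mu_\nu\to1$. Given $x_0\in X$, use Darboux's theorem to identify a small neighborhood $D$ of $x_0$ with a neighborhood of $0\in\He$. We arrange that $\xi_0$ is the standard form and that $T^{1,0}_{x_0}X$ is spanned by the $Z_\alpha$. Take a $\xi_0$-orthonormal frame $W_\alpha$ of $T^{1,0}X$ with $W_\alpha=Z_\alpha$ at $x_0$. Put $\mathcal D_0=Z_0=1$ and $\mathcal D_\alpha=k^{-1/2}\mu^{-1/(2n+2)}W_\alpha$, and for $0\leq\alpha,\beta\leq n$ put
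\[
K^{\alpha\beta}_g(x,y)=k^{-n-1}\sum_jg(t_j)\mathcal D_\alpha f_j(x)\ol{\mathcal D_\beta f_j(y)}.
\]
For points $y_\nu\to x_0$ let $\iota_\nu(\gamma)=y_\nu\,\delta_{k^{-1/2}}\gamma$.

\begin{lemma}\label{l:scale}
\textup{(i)} For $g\in\cC^\infty_c(\R_+)$ we have $|K^{\alpha\beta}_g(x,y)|\leq C_N(1+k|y^{-1}x|^2_\He)^{-N}$ on $D\times D$, for every $N$. For $g$ with support in a fixed compact set, $C_N$ is bounded by a seminorm of $g$. The same is true for the constants in the off-diagonal estimate of Lemma~\ref{l:exp}.

\textup{(ii)} For $g\in\cC_c(\R)$ with support in a fixed compact set, $|K^{\alpha\beta}_g|\leq C\sup|g|$.

\textup{(iii)} For $g\in\cC_c(\R)$, locally uniformly on $\He\times\He$,
\[
K^{\alpha\beta}_g(\iota_\nu\gamma,\iota_\nu\gamma')\to\int_0^\infty g(t)\,Z_{\alpha,\gamma}\ol Z_{\beta,\gamma'}\Pi_t(\gamma,\gamma')\,dt .
\]
If $g\in\cC^\infty_c(\R_+)$, the convergence holds with all derivatives.
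\end{lemma}

\begin{proof}
Write $\gamma=(z,\theta)$, $\gamma'=(w,\theta')$. By Taylor's formula, $k\varphi(\iota_\nu\gamma,\iota_\nu\gamma')$ converges with all derivatives to $\theta-\theta'$ plus a quadratic form in $(z,\ol z,w,\ol w)$. The fields $\mathcal D_\alpha$ pull back to fields converging to $Z_\alpha$. So the limit is annihilated by the $\ol Z_\alpha$ in $\gamma$ and by the $Z_\alpha$ in $\gamma'$, and it vanishes on the diagonal. The function $\varphi_0$ has the same form and the same properties. The difference is therefore a polynomial in $(z,\ol w)$ vanishing for $z=w$, hence zero. With Lemma~\ref{l:exp}, this proves (iii) for $g\in\cC^\infty_c(\R_+)$.

The same Taylor expansion shows that $|\varphi(x,y)|\geq c|y^{-1}x|^2_\He$ if $D$ is small. Also, $W_{\alpha,x}\varphi$ and $\ol W_{\beta,y}\varphi$ are $O(|y^{-1}x|_\He)$. Integration by parts in $t$ now gives the bound in (i). The dependence on $g$ follows from the uniform boundedness principle.

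Summing \eqref{e:diag} over dyadic intervals, and using elliptic estimates for the lowest eigenfunctions, we get
\[
\sum_{t_j\leq\epsilon}|\mathcal D_\alpha f_j|^2\leq C(1+\epsilon k)^{n+1}
\]
for $\epsilon$ in a bounded set. By the Cauchy--Schwarz inequality this gives (ii). It also shows that the terms with $t_j\leq\epsilon$ contribute $O(\epsilon^{n+1})+o(1)$ to $K_g^{\alpha\beta}$. Hence (iii) extends to $\cC_c(\R)$ by approximation.
\end{proof}

\begin{lemma}\label{l:emb}
For $\mu$ in a compact subset of $\cP$ and all large $k$, the map $F_k$ is a CR embedding.
\end{lemma}

\begin{proof}
It suffices to consider sequences as above. If $F_k(x_\nu)=F_k(y_\nu)$, then $K_{\chi,k}(x_\nu,y_\nu)=K_{\chi,k}(y_\nu,y_\nu)\geq ck^{n+1}$. After passing to a subsequence, Lemma~\ref{l:scale}(i) gives $x_\nu=\iota_\nu\gamma_\nu$ with $\gamma_\nu$ bounded. By Lemma~\ref{l:scale}(iii),
\[
k^{-n-1}|F_k(\iota_\nu\gamma)-F_k(\iota_\nu0)|^2\to\pi^{-n-1}\int\chi(t)t^n\big(1-e^{-t|z|^2/2}\cos t\theta\big)dt
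\]
with all derivatives. The limit is positive for $\gamma\neq0$ and has positive definite Hessian at $0$. So for large $\nu$ the left side is at least $c(|z|^2+\theta^2)$ on any given bounded set. Hence $F_k$ is an injective immersion.
\end{proof}

\subsection{Convexity of the spectral action}

\begin{proof}[Proof of Theorem~\ref{t:D}]
Suppose that the theorem is false. Let $V_\nu$ be the span of the first $\nu$ eigenfunctions of $\Lambda$. Then there are $k_\nu\to+\infty$, a convergent sequence $\mu_\nu$, and functions $u_\nu\perp V_\nu$ with
\begin{equation}\label{e:contra}
\|u_\nu\|=1,\qquad d^2\cZ_{k_\nu}(\mu_\nu)(u_\nu,u_\nu)\leq k_\nu^n .
\end{equation}
The $u_\nu$ tend weakly to zero. We obtain a contradiction by showing that the associated functions $v_\nu$ have a subsequence which converges in $L^2$. Since \eqref{e:hess} does not involve $\xi_0$, we may assume for this purpose that $\mu_\nu\to1$. We drop the index $\nu$.

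\smallskip
\emph{Step 1: reduction to a difference form.}
Choose $\psi\in\cC^\infty_c(\R)$ with $0\leq\psi\leq1$ and $\psi=1$ on $[0,2t_*]$. If $t_i>2t_*$, then
\begin{equation}\label{e:tail}
-\big[\chi|M_{ij}|^2\big]_{t_i,t_j}=\frac{\chi(t_j)|M_{ij}(t_j)|^2}{t_i-t_j}\geq0,
\end{equation}
and likewise with $i,j$ exchanged. So the right side of \eqref{e:hess} can only decrease if we insert the factor $\psi(t_i)\psi(t_j)$ in the sum. Consider the real symmetric kernel
\[
J_k(x,y)=\sum_{i,j}\psi(t_i)\psi(t_j)\big[\chi(t)m_{ij}(t,x)\ol{m_{ij}(t,y)}\big]_{t_i,t_j}.
\]
By \eqref{e:stokes}, $\int m_{ij}(t,\cdot)dV_\xi=\delta_{ij}(nt_j-(n+1)t)$. Therefore
\[
\int J_k(x,y)dV_\xi(y)=\sum_j\Big((n+1)t\chi|f_j(x)|^2-\big(t\chi'+(n+1)\chi\big)m_{jj}(t,x)\Big)\Big|_{t=t_j}.
\]
By \eqref{e:diag} this equals
\begin{equation}\label{e:mass}
\frac{k^{n+1}}{2\pi^{n+1}}\int\big(t\chi'+2(n+1)\chi\big)t^{n+1}dt+O(k^n)=e_\infty k^{n+1}+O(k^n).
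\end{equation}
The leading term is the same as that of $e_k$. Consequently
\begin{equation}\label{e:q}
\begin{split}
&d^2\cZ_k(\mu)(u,u)\geq\mathfrak q_k(v)-Ck^n\|v\|^2,\\
&\mathfrak q_k(v):=\frac12\iint J_k(x,y)(v(x)-v(y))^2dV_\xi(x)dV_\xi(y).
\end{split}
\end{equation}

\smallskip
\emph{Step 2: the limit kernel.}
In a chart as in Lemma~\ref{l:scale}, $k^{-2n-2}J_k$ is a finite linear combination of sums
\[
k^{-2n-2}\sum_{i,j}\Phi(t_i,t_j)\,\mathcal D_\alpha f_j(x)\ol{\mathcal D_\beta f_j(y)}\cdot\ol{\mathcal D_\alpha f_i(x)}\mathcal D_\beta f_i(y),
\]
where $\Phi(t_1,t_2)=\psi(t_1)\psi(t_2)[t^l\chi(t)]_{t_1,t_2}$ and $l\in\{0,1,2\}$. The function $\Phi$ vanishes unless $t_1$ or $t_2$ is in $\supp\chi$. So it is the sum of an element of $\cC^\infty_c(\R_+\times\R)$ and an element of $\cC^\infty_c(\R\times\R_+)$. By Fourier series, each of these is a rapidly convergent sum of products $g_1(t_1)g_2(t_2)$ with one factor in $\cC^\infty_c(\R_+)$.

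Apply Lemma~\ref{l:scale}(i) to that factor and (ii) to the other. We find that $J_k=O(k^{-\infty})$ away from the diagonal, and that on $D\times D$
\begin{equation}\label{e:Jdecay}
|J_k(x,y)|\leq C_Nk^{2n+2}(1+k|y^{-1}x|_\He^2)^{-N}.
\end{equation}
By (iii), $k^{-2n-2}J_k(\iota_\nu\gamma,\iota_\nu\gamma')$ converges locally uniformly to a kernel $J(\gamma'^{-1}\gamma)$. The function $J$ is rapidly decreasing, and $\int_\He J=e_\infty$ by \eqref{e:mass}.

Let $f,g$ be CR functions on $\He$ with $-i\pr_\theta f=t_2f$ and $-i\pr_\theta g=t_1g$. Then $\Delta_bf=nt_2f$ and $\Delta_b\ol g=nt_1\ol g$, and the Leibniz rule gives
\[
\sum_{\alpha=1}^nZ_\alpha f\,\ol{Z_\alpha g}-(n+1)tf\ol g=T(f\ol g),\qquad T=\tfrac n2(t_1+t_2)-(n+1)t-\tfrac12\Delta_b .
\]
Using this in both variables, we obtain
\begin{equation}\label{e:J}
J(y^{-1}x)=\int_0^\infty\!\!\int_0^\infty\psi(t_1)\psi(t_2)\Big[\chi(t)\,T_xT_y\big(\Pi_{t_2}\ol{\Pi_{t_1}}\big)(x,y)\Big]_{t_1,t_2}dt_1dt_2 .
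\end{equation}

\smallskip
\emph{Step 3: positivity on the Heisenberg group.}
Let $\tau=t_2-t_1>0$. The generating function $\sum r^\ell L^{n-1}_\ell(y)=(1-r)^{-n}e^{-yr/(1-r)}$, with $r=t_1/t_2$, and \eqref{e:landau} give
\[
\Pi_{t_2}\ol{\Pi_{t_1}}=\frac{t_1^n}{2\pi^{n+1}}\sum_{\ell\geq0}\Big(\frac{t_1}{t_2}\Big)^\ell\Pi_{\tau,\ell}.
\]
On $\Pi_{\tau,\ell}$, both $T_x$ and $T_y$ act by the scalar $nt_1-\ell\tau-(n+1)t$. This scalar is $-(t_1+\ell\tau)$ at $t=t_1$ and $-(t_2+(n+\ell)\tau)$ at $t=t_2$. So by \eqref{e:J}, convolution with $J$ is a function of $(-i\pr_\theta,\Delta_b)$, with multiplier
\[
\widehat J(\tau,\ell)=\int_0^\infty\frac{\psi(t_1)\psi(t_2)t_1^n}{2\pi^{n+1}}\Big(\frac{t_1}{t_2}\Big)^\ell\,\frac{\chi(t_2)(t_2+(n+\ell)\tau)^2-\chi(t_1)(t_1+\ell\tau)^2}{\tau}\,dt_1 .
\]
Since $J$ is real and symmetric, the multiplier is even in $\tau$. Take $t=t_2$ as the variable of integration in the first term and $t=t_1$ in the second. With $\epsilon=\tau/t$, this gives
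\[
e_\infty-\widehat J(\tau,\ell)=\frac1{2\pi^{n+1}}\int\chi(t)t^{n+1}\,\mathfrak m\,dt,
\]
where
\[
\mathfrak m=n-\frac{(1-\epsilon)_+^{n+\ell}\,(1+(n+\ell)\epsilon)^2}{\epsilon}+\psi(t+\tau)\,\frac{(1+\epsilon)^{-\ell}(1+\ell\epsilon)^2}{\epsilon}.
\]

If $\epsilon\geq1$, then $\mathfrak m\geq n$. Let $\epsilon<1$ and $t\in\supp\chi$, so that $\psi(t+\tau)=1$. Put $a_l=(1-\epsilon)^l(1+l\epsilon)^2$. A direct computation gives
\[
a_{l+1}-a_l=\epsilon(1-\epsilon)^l\big(1-\epsilon-(l+1)^2\epsilon^2\big)\leq\epsilon(1-\epsilon)^{l+1}.
\]
Since $(1+\epsilon)^{-\ell}\geq(1-\epsilon)^\ell$, it follows that
\[
\mathfrak m\geq n-\frac{a_{n+\ell}-a_\ell}\epsilon\geq\sum_{l=\ell+1}^{\ell+n}\big(1-(1-\epsilon)^l\big)\geq1-e^{-\epsilon(n+\ell)}.
\]
We conclude that
\begin{equation}\label{e:mult}
e_\infty-\widehat J(\tau,\ell)\geq c\min\big(1,|\tau|(n+2\ell)\big),\qquad c>0.
\end{equation}
For real $v\in L^2(\He)$ put $\mathcal E_k(v)=(\min(\Delta_b,k)v|v)$. After a dilation, \eqref{e:mult} becomes
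\begin{equation}\label{e:model}
\mathfrak q^0_k(v):=\frac{k^{2n+2}}2\iint J\big(\delta_{\sqrt k}(y^{-1}x)\big)(v(x)-v(y))^2dx\,dy\geq ck^n\mathcal E_k(v).
\end{equation}

\smallskip
\emph{Step 4: localization.}
Split $v\in L^2(\He)$ as $v'+v''$, where $v'=1_{[0,k]}(\Delta_b)v$. Then
\begin{equation}\label{e:split}
(\Delta_bv'|v')+k\|v''\|^2=\mathcal E_k(v).
\end{equation}
Every $\gamma\in\He$ is joined to $0$ by a horizontal path of length at most $C|\gamma|_\He$. Hence
\begin{equation}\label{e:transl}
\int|v(y\,\delta_{k^{-1/2}}\gamma)-v(y)|^2dy\leq Ck^{-1}(1+|\gamma|_\He)^2\,\mathcal E_k(v).
\end{equation}

Fix $x_0\in X$ and $\eta>0$. The convergence in Step 2 holds for every sequence $y_\nu\to x_0$. Together with \eqref{e:Jdecay}, this gives a neighborhood $U\Subset D$ of $x_0$ such that, for large $\nu$,
\[
\big|k^{-2n-2}J_k(x,y)\mu(x)\mu(y)-J(\gamma)\big|\leq\eta\,(1+|\gamma|_\He)^{-2n-5}
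\]
whenever $y\in U$ and $x=y\,\delta_{k^{-1/2}}\gamma\in D$.

Let $v$ be supported in $U$. Only pairs $(x,y)$ with at least one point in $U$ contribute to $\mathfrak q_k(v)$ and $\mathfrak q^0_k(v)$. Those with the other point outside $D$ contribute $O(k^{-\infty})\|v\|^2$. The homogeneous dimension of $\He$ is $2n+2$, so \eqref{e:transl} yields
\[
|\mathfrak q_k(v)-\mathfrak q_k^0(v)|\leq C\eta k^n\mathcal E_k(v)+O(k^{-\infty})\|v\|^2,
\]
with $C$ independent of $\eta$. For small $\eta$, \eqref{e:model} gives $\mathfrak q_k(v)\geq\frac c2k^n\mathcal E_k(v)-\|v\|^2$ for large $\nu$.

Cover $X$ by finitely many such sets $U$, and take real smooth functions $\phi_a$ supported in them with $\sum\phi_a^2=1$. For arbitrary $v$ we have
\[
\sum_a\mathfrak q_k(\phi_av)-\mathfrak q_k(v)=\frac12\iint J_k(x,y)v(x)v(y)\sum_a(\phi_a(x)-\phi_a(y))^2dV_\xi(x)dV_\xi(y).
\]
By \eqref{e:Jdecay} and Schur's test, the right side is $O(k^n)\|v\|^2$. With \eqref{e:q}, we arrive at
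\[
k^{-n}d^2\cZ_k(\mu)(u,u)\geq\frac c2\sum_a\mathcal E_k(\phi_av)-C\|v\|^2 .
\]
So by \eqref{e:contra}, each sequence $\mathcal E_{k_\nu}(\phi_av_\nu)$ is bounded. In the splitting \eqref{e:split} of $\phi_av_\nu$, the second part tends to zero in $L^2$. The first part is bounded in $H^{1/2}_{\rm loc}$ by the subelliptic estimate. By Rellich's theorem $v_\nu$ has a convergent subsequence, which is the desired contradiction.
\end{proof}

\subsection{Sobolev estimates and regularity}
Fix an integer $s\geq n+2$. By Lemma~\ref{l:var},
\begin{equation}\label{e:dR}
(dR_k(\mu)u|u')=\frac{n+1}{\kappa k^n}\,d^2\cZ_k(\mu)(u,u').
\end{equation}
In particular $dR_k(\mu)$ is symmetric.

\begin{lemma}\label{l:gard}
For $\mu$ in a smooth family, large $k$ and real $u\in H^s$,
\[
(\Lambda^sdR_k(\mu)u|\Lambda^su)\geq\|u\|_s^2-Ck^N\|u\|^2 .
\]
\end{lemma}

\begin{proof}
We examine the operator defined by the quadratic form \eqref{e:hess}. The first term is multiplication by $w_k=e_k/((n+1)^2\mu)$, and $w_k\geq ck^{n+1}$. There are $O(k^{n+1})$ eigenfunctions with $t_j\leq2t_*$, and each of their Sobolev norms is polynomially bounded. So the terms with $t_i,t_j\leq2t_*$ give a smoothing operator with polynomial bounds. By \eqref{e:tail}, the remaining terms add up to
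\[
\frac2k\sum_j\chi(t_j)(E_jS_ju|S_ju),\qquad E_j=\sum_{t_i>2t_*}\frac{f_i\otimes\ol f_i}{\lambda_i-\lambda_j},
\]
where
\[
S_ju=(\dot Q-\lambda_j\dot B)f_j=\tfrac n{n+1}\Pi\nabla^*\big(\mu^{-\frac1{n+1}}u\nabla f_j\big)-\lambda_j\Pi(uf_j).
\]
By \eqref{e:half}, $S_j\in\Psi^{1/2}_{1/2,1/2}$ with polynomial bounds. For $t_j\leq t_*$, the coefficient of $f_i\otimes\ol f_i$ in $E_j-E(-1)$ is $O(k(1+\lambda_i)^{-2})$. So this difference maps $H^\sigma_b$ to $H^{\sigma+2}_b$ with norm $O(k)$. By Lemma~\ref{l:lift}, $E(-1)\Pi$ is a nonnegative element of $\Psi^{-1}_{1/2,1/2}$.

Altogether, our operator is $w_k+\mathcal B_k+\mathcal B'_k$. Here $\mathcal B_k\in\Psi^0_{1/2,1/2}$ is nonnegative and $\mathcal B'_k$ maps $H^{s-1}$ to $H^s$, and all three terms have polynomial bounds. Commuting $\Lambda^s$ with the first two gains half a derivative. By \eqref{e:dR} we get
\[
(\Lambda^sdR_k(\mu)u|\Lambda^su)\geq ck\|u\|^2_s-Ck^N\|u\|_{s-1/2}\|u\|_s,
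\]
and the lemma follows by interpolation.
\end{proof}

\begin{lemma}\label{l:reg}
Let $\mu\in H^s$ be as in Lemma~\ref{l:smooth}. If $e_k(\mu)>0$ on $X$ and $\beta_k(\mu)$ is smooth, then $\mu$ is smooth.
\end{lemma}

\begin{proof}
Put $\Gamma=\nabla F_k\in H^s$ and $h=(n+1)H(F_k)-k\beta_k$. By Definition~\ref{d:bal}, $h=ke_k=n\mu^{-1/(n+1)}|\Gamma|^2$. Hence $h$ and $\Gamma$ vanish nowhere, and
\begin{equation}\label{e:mu}
\mu^{\frac1{n+1}}=n|\Gamma|^2/h .
\end{equation}
Let $A_0^{-1}$ be the partial inverse of $A_{\xi_0}$, which is a Toeplitz operator of order $-1$. The orthogonal projection onto $\nabla H^{1/2}_b$ is $\mathcal G=\nabla A_0^{-1}\Pi\nabla^*\in\Psi^0_{1/2,1/2}$. We let it act on each component of $\Gamma$.

Assume that $\Gamma\in H^\sigma$, where $\sigma\geq s$ and $2\sigma$ is an integer. We show that $\Gamma\in H^{\sigma+1/2}$. Modulo constants $F_k=A_0^{-1}\Pi\nabla^*\Gamma$, so $F_k$ and $h$ lie in $H^{\sigma+1/2}$. By \eqref{e:mu}, $\mu\in H^\sigma$. The eigenvalue equation gives
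\[
\mathcal G(\mu^{\frac n{n+1}}\nabla f_j)=\lambda_j\nabla A_0^{-1}\Pi(\mu f_j)\in H^{\sigma+1/2}
\]
for each component of $F_k$. Thus
\begin{equation}\label{e:plap}
\mathcal G\big(h^{-n}|\Gamma|^{2n}\Gamma\big)\in H^{\sigma+1/2},\qquad\mathcal G\Gamma=\Gamma .
\end{equation}

Let $l=\lfloor\sigma\rfloor$ and $\delta=\sigma+\frac12-l\in\{\frac12,1\}$. Let $\mathcal Y$ be a product of $l$ real vector fields, and put $\Gamma'=\mathcal Y\Gamma\in H^{\delta-1/2}$. By the chain rule and Moser's estimates,
\[
\mathcal Y(h^{-n}|\Gamma|^{2n}\Gamma)\equiv\mathcal A\Gamma'\mod H^\delta,\qquad\mathcal A=h^{-n}\big(|\Gamma|^{2n}+2n|\Gamma|^{2n-2}\Gamma\operatorname{Re}\langle\cdot,\Gamma\rangle\big).
\]
The real linear map $\mathcal A$ is symmetric, positive definite and of class $\cC^1$. The commutator $[\mathcal Y,\mathcal G]$ maps $H^\sigma$ to $H^\delta$. So \eqref{e:plap} gives $\mathcal M\Gamma'\in H^\delta$, where $\mathcal M=\mathcal G\mathcal A\mathcal G+1-\mathcal G$ is positive definite on $L^2$.

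The operators $\Lambda_\epsilon=\Lambda^\delta(1+\epsilon\Lambda)^{-1}$, $0<\epsilon\leq1$, form a bounded set in $\Psi^\delta_{1,0}$. Hence $[\Lambda_\epsilon,\mathcal G]\colon H^{\delta-1/2}\to L^2$ is uniformly bounded. So is $[\Lambda_\epsilon,\mathcal A]\colon L^2\to L^2$, by the commutator theorem for Lipschitz functions \cite{CM}. Therefore
\[
\|\Lambda_\epsilon\Gamma'\|\leq C\|\mathcal M\Lambda_\epsilon\Gamma'\|\leq C\big(\|\mathcal M\Gamma'\|_\delta+\|\Gamma'\|_{\delta-1/2}\big).
\]
Letting $\epsilon\to0$ gives $\Gamma'\in H^\delta$, and so $\Gamma\in H^{\sigma+1/2}$. By induction $\Gamma$ and $F_k$ are smooth, and then so is $\mu$ by \eqref{e:mu}.
\end{proof}

\subsection{Construction of balanced forms}
Let $\cK\subset\cP_1$ be a nonempty compact set of forms of constant scalar curvature. Apply Theorem~\ref{t:D} to the closed convex hull of $\cK$ in the space of densities, which is compact. We may take $\cU$ open and convex. Let $P$ be the orthogonal projection onto $V$, and put $P^\perp=1-P$ and $V_1=\{p\in V:\int p\,dV_0=1\}$. Since $1\in V$, a density $\mu$ belongs to $\cP_1$ if and only if $P\mu\in V_1$.

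\begin{lemma}\label{l:red}
There are a bounded open neighborhood $O$ of $P\cK$ in $V_1$ and a smooth family $\Td\mu(p,h)\in\cU$, $p\in\ol O$, $0\leq h\leq h_0$, with the following properties.
\begin{enumerate}
\item[(a)] $P\Td\mu(p,h)=p$, $R(\Td\mu(p,0))\in V$, and $\Td\mu(P\mu,0)=\mu$ for $\mu\in\cK$.
\item[(b)] For large $k$ and $p\in\ol O$, there is exactly one $\mu_k(p)\in\cU\cap P^{-1}(p)$ with $R_k(\mu_k(p))\in V$. It minimizes $\cZ_k$ on $\cU\cap P^{-1}(p)$.
\item[(c)] $\mu_k(p)-\Td\mu(p,1/k)=O(k^{-\infty})$ in $\cC^1(\ol O,H^s)$ for every $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{t:D} and \eqref{e:dR},
\begin{equation}\label{e:coer}
(dR_k(\mu)u|u)\geq c\|u\|^2\quad\text{for }\mu\in\cU,\ u\perp V,\ k\geq k_0 .
\end{equation}
By Lemma~\ref{l:Rk}, the same inequality holds for $dR(\mu)$. So $\cZ_k$ and $\mathcal S$ are strictly convex on the convex sets $\cU\cap P^{-1}(p)$. Their critical points on these sets are the solutions of $P^\perp R_k=0$ and $P^\perp R=0$, respectively. This proves the uniqueness and the minimality in (b).

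By \eqref{e:lin} and subellipticity \cite{FS}, $P^\perp dR(\mu)$ is an isomorphism $S^{r+2}\cap V^\perp\to S^r\cap V^\perp$ for all Folland--Stein spaces $S^r$. The implicit function theorem gives solutions $\mu^0(p)\in\cU\cap P^{-1}(p)$ of $P^\perp R=0$ for $p$ near any point of $P\cK$. They are smooth in $(p,x)$ by subelliptic regularity. By uniqueness they agree on overlaps, and $\mu^0(P\mu)=\mu$ for $\mu\in\cK$. We choose $O$ with $\ol O$ inside their domain.

Consider $\mu^0+h\mu^1+\cdots+h^l\mu^l$, with $\mu^1,\ldots,\mu^l\perp V$ smooth in $(p,x)$. By Lemma~\ref{l:Rk} and Taylor's formula, the value of $P^\perp R_{1/h}$ on this family has an expansion in powers of $h$. Adding $h^{l+1}\mu^{l+1}$ leaves the coefficients up to $h^l$ unchanged, and adds $P^\perp dR(\mu^0)\mu^{l+1}$ to that of $h^{l+1}$. So we can cancel the coefficients one after another. Borel's lemma gives a smooth family $\Td\mu$ satisfying (a), with
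\begin{equation}\label{e:approx}
P^\perp R_k(\Td\mu(p,1/k))=O(k^{-\infty})\quad\text{with all derivatives in $(p,x)$}.
\end{equation}

Fix $s\geq n+2$, and let $\mathcal L=P^\perp dR_k(\Td\mu(p,1/k))$ act on $H^s\cap V^\perp$. By symmetry and Lemma~\ref{l:exp}, $\|P\,dR_k\,u\|_s\leq C\|u\|$. Hence Lemma~\ref{l:gard} and \eqref{e:coer} show that $\mathcal L$ is coercive for the inner product $(\Lambda^s\cdot|\Lambda^s\cdot)+k^{N}(\cdot|\cdot)$, if $N$ is large enough. By the Lax--Milgram lemma, $\mathcal L$ is invertible and $\|\mathcal L^{-1}\|=O(k^N)$.

By Lemma~\ref{l:smooth} and \eqref{e:approx}, the map $w\mapsto w-\mathcal L^{-1}P^\perp R_k(\Td\mu+w)$ is a contraction of a ball of radius $k^{-N'}$ in $H^s\cap V^\perp$, for a fixed $N'$ and all large $k$. Its fixed point $w$ is $O(k^{-\infty})$ and depends smoothly on $p$. Differentiating the equation in $p$, and using Lemma~\ref{l:smooth} and \eqref{e:approx} again, gives $\pr_pw=O(k^{-\infty})$.

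Put $\mu_k(p)=\Td\mu+w$. Then $\beta_k(\mu_k(p))\in V$, and $e_k(\mu_k(p))>0$ for large $k$ by Lemma~\ref{l:smooth} and \eqref{e:diag}. So $\mu_k(p)$ is smooth by Lemma~\ref{l:reg}. For any larger $s$, the same construction gives the same fixed point once $k$ is large. This proves (c), and shows that $\mu_k(p)\in\cU$ for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:B}]
By Lemma~\ref{l:comp} we may take $\cK=\mathscr Y$. Put $\mathcal N=\cU\cap P^{-1}(O)$ and
\[
\phi_k(p)=\frac n{\kappa k^n}\Big(\cZ_k(\mu_k(p))-\frac{I_{n+1}}{2(n+1)\pi^{n+1}}k^{n+1}\Big).
\]
By \eqref{e:Zexp}, Lemma~\ref{l:red}(c) and Lemma~\ref{l:smooth}, $\phi_k$ converges uniformly on $\ol O$ to $\mathcal S(\Td\mu(p,0))$. This limit is at least $Y(X)$, with equality exactly on $P\mathscr Y\subset O$. So for large $k$, $\phi_k$ attains its minimum at a point $p_k\in O$. The points $p_k$ accumulate only on $P\mathscr Y$, and $\phi_k(p_k)\to Y(X)$.

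Let $\xi_k$ have density $\mu_k(p_k)$. By Lemma~\ref{l:red}(b), it minimizes $\cZ_k$ on $\mathcal N$. This set is open in $\cP_1$, so $\xi_k$ is $k$-balanced by Lemma~\ref{l:var}. The convergence follows from Lemma~\ref{l:red}(a) and (c), and the embedding property from Lemma~\ref{l:emb}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:A}]
Part (ii) follows from Lemma~\ref{l:Rk}, since $R_k=R+O(k^{-1})$ uniformly on compact subsets of $\cP$.

For (i), let $\mu_\infty$ be the density of $\xi_\infty$, and take $\cK=\{\mu_\infty\}$ and $p_\infty=P\mu_\infty$. By Lemma~\ref{l:red}(b), the $k$-balanced forms in $\cU\cap P^{-1}(O)$ are the $\mu_k(p)$ for which the class $\Xi_k(p)$ of $R_k(\mu_k(p))$ in $V/\R$ vanishes. By Lemmas~\ref{l:Rk}, \ref{l:red}(c) and \ref{l:smooth}, and Borel's lemma,
\[
\Xi_k(p)=\Xi(p,1/k)+O(k^{-\infty})\quad\text{in }\cC^1(\ol O),
\]
where $\Xi$ is smooth and $\Xi(p,0)$ is the class of $R(\Td\mu(p,0))$. In particular $\Xi(p_\infty,0)=0$.

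We claim that $\pr_p\Xi(p_\infty,0)$ is invertible. If it annihilates $\dot p$, then $u=\pr_p\Td\mu(p_\infty,0)\dot p$ has integral zero and $dR(\mu_\infty)u$ is constant. By \eqref{e:lin}, the function $(n+1)\Delta_bv-Rv$ is constant, and $v$ has mean zero for $dV_{\xi_\infty}$. Integration shows that the constant is zero. So $v=0$ by nondegeneracy, and $\dot p=Pu=0$. As $\dim V_1=\dim V/\R$, the claim follows.

The implicit function theorem gives a smooth curve $p(h)$ with $\Xi(p(h),h)=0$ and $p(0)=p_\infty$. It also gives a fixed ball $O'\subset O$ about $p_\infty$ in which $\Xi_k$ has exactly one zero $p_k$ for large $k$, and $p_k=p(1/k)+O(k^{-\infty})$. Take $\mathcal N=\cU\cap P^{-1}(O')$. The unique $k$-balanced density in $\mathcal N$ is
\[
\mu_k(p_k)=\Td\mu(p(1/k),1/k)+O(k^{-\infty}).
\]
This gives the asymptotic expansion, and Lemma~\ref{l:emb} gives the embedding.
\end{proof}

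\begin{proof}[Proof of Corollary~\ref{c:C}]
Part (i) follows from Theorem~\ref{t:B} and the results quoted after it, and from Lemma~\ref{l:emb} in the case of the sphere.

If $Y(X)\leq0$, then by Lemma~\ref{l:comp} there is a unique $\xi_\infty\in\cP_1$ of constant scalar curvature, and it is nondegenerate. By Theorem~\ref{t:A}(ii), the $k$-balanced forms in a given compact subset of $\cP_1$ lie in the neighborhood of Theorem~\ref{t:A}(i) when $k$ is large. The forms of Theorem~\ref{t:B} lie there too. This gives uniqueness. Finally, CR automorphisms preserve $\xi_\infty$, and hence the $\cC^m$ norms defined by its Webster metric. So for large $k$ all pull-backs of $\xi_k$ lie in that neighborhood. They are balanced, and therefore equal to $\xi_k$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} A.~Aribi and D.~N.~Son, \emph{Eigenvalues of the Kohn Laplacian and deformations of pseudohermitian structures on CR manifolds}, arXiv:1901.05881.

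\bibitem{BG} L.~Boutet de Monvel and V.~Guillemin, \emph{The spectral theory of Toeplitz operators}, Ann. of Math. Studies 99, Princeton Univ. Press, 1981.

\bibitem{BS} L.~Boutet de Monvel and J.~Sj\"ostrand, \emph{Sur la singularit\'e des noyaux de Bergman et de Szeg\H{o}}, Ast\'erisque 34--35 (1976), 123--164.

\bibitem{CHH} C.-C.~Chang, H.~Herrmann and C.-Y.~Hsiao, \emph{On the second coefficient in the semi-classical expansion of Toeplitz operators}, Anal. Math. Phys. (2025), doi:10.1007/s13324-025-01105-2; arXiv:2412.11697.

\bibitem{CC} J.-H.~Cheng and H.-L.~Chiu, \emph{Positive mass theorem and the CR Yamabe equation on 5-dimensional contact spin manifolds}, Adv. Math. 404 (2022).

\bibitem{CCY} J.-H.~Cheng, H.-L.~Chiu and P.~Yang, \emph{Uniformization of spherical CR manifolds}, Adv. Math. 255 (2014), 182--216.

\bibitem{CMY} J.-H.~Cheng, A.~Malchiodi and P.~Yang, \emph{A positive mass theorem in three dimensional Cauchy--Riemann geometry}, Adv. Math. 308 (2017), 276--347.

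\bibitem{CM} R.~Coifman and Y.~Meyer, \emph{Commutateurs d'int\'egrales singuli\`eres et op\'erateurs multilin\'eaires}, Ann. Inst. Fourier 28 (1978), 177--202.

\bibitem{DS} M.~Dimassi and J.~Sj\"ostrand, \emph{Spectral asymptotics in the semi-classical limit}, Cambridge Univ. Press, 1999.

\bibitem{D1} S.~K.~Donaldson, \emph{Scalar curvature and projective embeddings, I}, J. Differential Geom. 59 (2001), 479--522.

\bibitem{D2} S.~K.~Donaldson, \emph{Scalar curvature and projective embeddings, II}, Q. J. Math. 56 (2005), 345--356.

\bibitem{EI} A.~El Soufi and S.~Ilias, \emph{Critical metrics of the trace of the heat kernel on a compact manifold}, J. Math. Pures Appl. 81 (2002), 1053--1070.

\bibitem{Fa} J.~J.~Faran, \emph{The nonimbeddability of real hypersurfaces in spheres}, Proc. Amer. Math. Soc. 103 (1988), 902--904.

\bibitem{Fi} J.~Fine, \emph{Quantization and the Hessian of Mabuchi energy}, Duke Math. J. 161 (2012), 2753--2798.

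\bibitem{FS} G.~B.~Folland and E.~M.~Stein, \emph{Estimates for the $\ol\pr_b$ complex and analysis on the Heisenberg group}, Comm. Pure Appl. Math. 27 (1974), 429--522.

\bibitem{Fo} F.~Forstneri\v{c}, \emph{Embedding strictly pseudoconvex domains into balls}, Trans. Amer. Math. Soc. 295 (1986), 347--368.

\bibitem{HHL} H.~Herrmann, C.-Y.~Hsiao and B.~Lamel, \emph{Approximation of pseudohermitian structures via embeddings into spheres}, arXiv:2506.14033.

\bibitem{HHMS} H.~Herrmann, C.-Y.~Hsiao, G.~Marinescu and W.-C.~Shen, \emph{Semi-classical spectral asymptotics of Toeplitz operators on CR manifolds}, arXiv:2303.17319.

\bibitem{Hs} C.-Y.~Hsiao, \emph{Projections in several complex variables}, M\'em. Soc. Math. Fr. 123 (2010).

\bibitem{HSh} C.-Y.~Hsiao and O.~Shabtai, \emph{On the distribution kernels of Toeplitz operators on CR manifolds}, arXiv:2512.16506.

\bibitem{JL1} D.~Jerison and J.~M.~Lee, \emph{The Yamabe problem on CR manifolds}, J. Differential Geom. 25 (1987), 167--197.

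\bibitem{JL2} D.~Jerison and J.~M.~Lee, \emph{Intrinsic CR normal coordinates and the CR Yamabe problem}, J. Differential Geom. 29 (1989), 303--343.

\bibitem{MS} A.~Melin and J.~Sj\"ostrand, \emph{Fourier integral operators with complex-valued phase functions}, Lecture Notes in Math. 459, Springer, 1975, 120--223.

\bibitem{PS} M.~Palmieri and W.-C.~Shen, \emph{Toeplitz coefficients and the Lu--Tian correspondence on Sasakian manifolds}, arXiv:2611.21343.

\bibitem{RT} J.~Ross and R.~Thomas, \emph{Weighted projective embeddings, stability of orbifolds, and constant scalar curvature K\"ahler metrics}, J. Differential Geom. 88 (2011), 109--159.

\bibitem{Tak} Y.~Takeuchi, \emph{Nonnegativity of the CR Paneitz operator for embeddable CR manifolds}, Duke Math. J. 169 (2020), 3417--3438.

\bibitem{Tay} M.~E.~Taylor, \emph{Pseudodifferential operators}, Princeton Univ. Press, 1981.

\bibitem{Th} S.~Thangavelu, \emph{Harmonic analysis on the Heisenberg group}, Progr. Math. 159, Birkh\"auser, 1998.

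\bibitem{Tr} F.~Tr\`eves, \emph{Topological vector spaces, distributions and kernels}, Academic Press, 1967.

\end{thebibliography}

\end{document}
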